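\documentclass[oneside,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NH}{NH}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bG}{\mathbf G}
\newcommand{\bK}{\mathbf K}
\newcommand{\fa}{\mathfrak a}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\title{On the $\mathbb A^1$-invariance of higher $\K$-functors of isotropic reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
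\keywords{Isotropic reductive group, unstable $K$-theory, Serre problem, congruence subgroup}

\begin{document}
\begin{abstract}
We study the homology and the unstable Quillen $\K$-groups of a simple, not necessarily split, group $G$ of isotropic rank $r\geq2$ over an infinite field $k$. We show that $H_i(G(R[t]))=H_i(G(R))$ and $\K_i^G(R[t])=\K_i^G(R)$ for every regular $k$-algebra $R$ and all $i<r$. Hence these $\K$-groups are $\mathbb A^1$-homotopy groups of $G$. For $i<r-1$ the invariance also holds for non-constant group schemes. The proof rests on a higher centrality theorem for congruence subgroups. The same theorem shows that the completed cohomology of an arithmetic group is a trivial representation in all degrees below the rational rank.
\end{abstract}
\maketitle

\section{Introduction}

Let $R$ be a commutative ring. By a \emph{simple $R$-group} we mean a simply connected semisimple group scheme $G$ over $R$ whose geometric fibres have irreducible root systems. It has \emph{isotropic rank $\geq r$} if it contains $\mathbb G_m^r$. Typical non-split examples are $\SL_{r+1}$ of an Azumaya algebra and the spinor group of a quadratic form of Witt index $r$. If $r\geq2$ and $R$ contains an infinite field, the elementary subgroup $\E(R)\leq G(R)$ is normal and perfect \cite{PS,LuSt}. The \emph{unstable $\K$-functors} are then defined by the plus construction with respect to $\E(R)$:
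\[\K_i^G(R)=\pi_i(BG(R)^+),\quad i\geq1.\]
In particular, $\K_1^G(R)=G(R)/\E(R)$ and $\K_2^G(R)=H_2(\E(R),\ZZ)$.

The analogue of the Bass--Quillen problem asks whether $\K_i^G(R[t])=\K_i^G(R)$ for regular $R$. For rings containing a field and $i=1$ it was solved by A.~Stavrova for all groups of isotropic rank $\geq2$, see \cite{St14,St22}. For $i=2$ it was solved by S.~Sinchuk \cite{Si} for the split simply-laced groups containing $\mathsf A_4$, except $\mathsf E_8$. This extended \cite{Tu,LSV2}; see \cite{Bh} for a version with Laurent polynomials. Our first result treats isotropic groups of every type, in a range of degrees that grows with the rank.

\begin{thm}\label{thm:main}
Let $R$ be a regular ring containing an infinite field $k$, and let $G$ be a simple $R$-group of isotropic rank $\geq r\geq2$. Assume that either
\begin{itemize}
\item[(a)] $i\leq r-1$ and $G$ is extended from a $k$-group of isotropic rank $\geq r$, or
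\item[(b)] $i\leq r-2$.
\end{itemize}
Then the natural maps
\[H_i(\E(R),\ZZ)\to H_i(\E(R[t]),\ZZ),\qquad H_i(G(R),\ZZ)\to H_i(G(R[t]),\ZZ)\]
and, for $i\geq1$, $\K_i^G(R)\to\K_i^G(R[t])$ are isomorphisms.
\end{thm}

The range does not depend on $\dim R$. As far as we know, for non-split $G$ and $i\geq2$ such results were available only for classical groups in the stable range, or when $R$ is a field. The case of a field follows from the theorems of C.~Soul\'e and B.~Margaux, see \cite{So,Ma,Kn,We}. The inequality in (a) cannot be weakened to $i\leq r$: M.~Wendt \cite{We} gave a counterexample with $i=r=2$. We do not treat finite $k$, nor the degree $i=r-1$ for non-constant $G$.

In rank $\geq3$ the Steinberg group is a perfect central extension of $\E(R)$, see \cite{LSV1,Vo}. Its kernel is therefore a functorial quotient of $H_2(\E(R),\ZZ)$. So the case $i=2$ of Theorem~\ref{thm:main} also applies to the $\K_2$-functor defined by generators and relations, which is the one used in \cite{Si}.

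Denote by $\mathrm{KV}_i^G(R)=\pi_{i-1}G(R[\Delta^\bullet])$ the Karoubi--Villamayor groups.

\begin{cor}\label{cor:motivic}
Let $G$ be a simple group of isotropic rank $\geq r\geq2$ over an infinite field $k$, and let $R$ be a smooth $k$-algebra. The natural map
\[\K_i^G(R)\to\mathrm{KV}_i^G(R)=[S^{i-1}\wedge\mathrm{Spec}(R)_+,G]_{\mathbb A^1}\]
is bijective for $2\leq i<r$ and surjective for $i=r$.
\end{cor}

For $i=2$ compare \cite[Corollary~1.2]{Si} and, in the case $R=k$, the paper \cite{VW}.

Our second result concerns congruence subgroups over Dedekind domains.

\begin{thm}\label{thm:arith}
Let $\mathcal O$ be a Dedekind domain with fraction field $F\neq\mathcal O$, and let $G\leq\GL_n$ be a simple $F$-group of isotropic rank $\geq r\geq2$. For $0\neq h\in\mathcal O$ let $\Gamma(h)$ be the congruence subgroup of level $h$ in $G(F)\cap\GL_n(\mathcal O)$. Let $\FF$ be any field and $q<r$. Then $\E(F)$ acts trivially on $\varinjlim_hH^q(\Gamma(h),\FF)$. If $G$ is a Chevalley group embedded over $\mathcal O$, then for every fixed $h$ the group $\E(\mathcal O[1/h])$ acts trivially on $\varinjlim_NH^q(\Gamma(h^N),\FF)$.
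\end{thm}

For a global field one has $\E(F)=G(F)$, see \cite{Gi}. The case $q=1$ then reflects the centrality of the congruence kernel \cite{Ra}. For $\SL_n(\ZZ)$ we find that $\SL_n(\mathbb Q_p)$ acts trivially on $\varinjlim_NH^q(\Gamma(p^N),\FF_p)$ as soon as $n\geq q+2$. F.~Calegari and M.~Emerton \cite{CE} proved this for $n$ sufficiently large. Other results below the rank concern coefficients of characteristic zero \cite{BS} and the growth of torsion \cite{ABFG}.

The main technical ingredient is Theorem~\ref{thm:central}: below the rank, the group $\E(R[1/h])$ acts trivially on the homology of the pro-group of congruence subgroups of level $h^\infty$. For us it plays the role that the action on Steinberg pro-groups plays in \cite{LSV1,LSV2}. Its proof uses no presentation. Instead we let a congruence subgroup act on a complex of commuting lifts of a root element, a construction reminiscent of \cite{BB}. The second ingredient is a Horrocks theorem along a generic direction, Theorem~\ref{thm:horrocks}. The two are combined following the scheme of H.~Lindel and T.~Vorst \cite{Li,Vr}.

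\section{Preliminaries}

All rings are commutative. We write $R_h=R[1/h]$ and ${}^ab=aba^{-1}$. Homology has integral coefficients unless others are indicated.

\subsection{Frames}
Let $G$ be a reductive $R$-group and $S\leq G$ a split torus. A point $x\in X_*(S)\otimes\mathbb R$ defines a parabolic subgroup $P_x=U_x\rtimes L_x$. The weights $\alpha$ of $U_x$ and of $L_x$ are those with $\alpha(x)>0$ and $\alpha(x)=0$, respectively. As a scheme, $U_x$ is a vector bundle. Suppose that $x$ is a cocharacter. Then for $v\in U_x$ the element ${}^{x(T)}v$ is polynomial in $T$ and equals $1$ at $T=0$. Moreover, $U_x$ has an $L_x$-stable central series whose quotients are vector groups on which $x(c)$ acts by positive powers of $c$.

\begin{dfn}
A \emph{frame of rank $r$} on $G$ consists of the following data:
\begin{itemize}
\item a split torus $S$ of rank $r$ in the derived group, whose nonzero weights on $\mathrm{Lie}(G)$ form a (possibly non-reduced) root system $\Phi$ of rank $r$;
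\item a base $\Pi$ of $\Phi$;
\item for each $\alpha\in\Phi$ an element $w_\alpha\in U_{-\alpha}(R)U_\alpha(R)U_{-\alpha}(R)$ which normalizes $S$ and acts on it as the reflection $s_\alpha$. Here $U_{\pm\alpha}$ are the relative root subgroups.
\end{itemize}
\end{dfn}

Over a local ring every maximal split torus of the derived group is part of a frame, see \cite[Exp.~XXVI, \S\S6--7]{SGA} and the summary in \cite[\S2]{Vo}.

Given a frame, let $P_J$, $J\subseteq\Pi$, be the standard parabolic subgroups. Put $P=P_\varnothing$, and let $U$, $U^-$ be the unipotent radicals of $P$ and of its opposite. Represent each $w\in W(\Phi)$ by a product $\dot w$ of the elements $w_\alpha$. We call $v\in U(R)$ \emph{generic} if $v\dot w$ lies in the big cell $U^-P$ for all $w$.

\begin{lemma}\label{lem:generic}
Over an algebraically closed field the closure of $U\dot wP/P$ contains the base point of $G/P$. Over a local ring with infinite residue field generic elements exist.
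\end{lemma}
\begin{proof}
The closure of $U\dot wP/P=P\dot wP/P$ is projective and $P$-stable. So it contains a fixed point of a Borel subgroup of $P$, and the base point is the only such point. It follows that genericity is a fibrewise nonempty open condition on the affine space $U$.
\end{proof}

Frames and generic elements are preserved by base change. If they exist over $R_{\mathfrak p}$, then they exist over $R_h$ for some $h\notin\mathfrak p$.

\subsection{Elementary subgroups}
Let $G$ be simple of isotropic rank $\geq2$. For an $R$-algebra $A$ the group $\E(A)$ is generated by the $A$-points of the unipotent radicals of any two opposite proper parabolic subgroups. It is normal in $G(A)$ by \cite{PS}, and it is perfect if $A$ contains an infinite field \cite{LuSt}. We use the following theorem.

\begin{thm}[Stavrova \cite{St22}]\label{thm:K1}
Let $R$ be a regular domain containing a field. Then every $g\in G(R[t])$ with $g(0)=1$ lies in $\E(R[t])$. If $R$ is local, then $G(R)\cap\E(\mathrm{Frac}\,R)=\E(R)$.
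\end{thm}

Now let $G$ have a frame of rank $\geq2$. The system $\Phi$ is irreducible. Let $\theta$ be its highest root, so that $U_\theta$ is a vector group. Write $w_\theta=y\,e(1)\,y'$, where $y,y'\in U_{-\theta}(R)$ and $e\colon\mathbb G_a\to U_\theta$ is linear. The group $U_\theta$ is central in the unipotent radical of every proper $P_J$. Hence
\begin{equation}\label{eq:commute}
[e(c),{}^pe(c')]=1\quad\text{for }p\in P_J(A),\ J\neq\Pi.
\end{equation}
Fix a strictly dominant cocharacter $\lambda$ of $S$, and put $\mu=\lambda-s_\theta\lambda$ and $m=\langle\theta,\lambda\rangle>0$. For $c\in A^\times$ we have
\begin{equation}\label{eq:weyl}
\mu(c)w_\theta={}^{\lambda(c)}w_\theta={}^{\lambda(c)}y\cdot e(c^m)\cdot{}^{\lambda(c)}y'.
\end{equation}
For every root $\alpha$ the element $(\lambda-s_\alpha\lambda)(c)=[\lambda(c),w_\alpha]$ lies in $\E(A)$. Thus $\mu(c)\in\E(A)$, and every cocharacter of $S$ has a positive multiple with values in $\E$.

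\subsection{Tits complexes}
Let $G$ be reductive with a frame of rank $r\geq1$, and let $A$ be a nonzero $R$-algebra. The cosets $gP_J(A)$ with $g\in G(A)$ and $J\neq\Pi$, ordered by reverse inclusion, form a simplicial complex $\cT(A)$ of dimension $r-1$. Let $C$ be the closed chamber corresponding to $P(A)$. The subcomplex $\Sigma=\bigcup_w\dot wC$ is the unit sphere of $X_*(S)\otimes\mathbb R$. The stabilizer of $x\in\Sigma$ is $P_x(A)$.

\begin{lemma}\label{lem:cone}
Let $g\in G(A)$ and $X\subseteq U^-(A)$. Every map from a sphere of dimension $\leq r-2$ to $gXC$ is null-homotopic in $gX\Sigma$.
\end{lemma}
\begin{proof}
Put $\Sigma_J=\{x\in\Sigma\mid\alpha(x)\leq0\text{ for }\alpha\in J\}$. This subcomplex is contractible for $J\neq\varnothing$, so it is always $(r-2)$-connected. It is fixed pointwise by $U^-(A)\cap P_J(A)$. Hence to a simplex $\sigma=gnP_J(A)$, $n\in X$, we may attach the subcomplex $gn\Sigma_J$, which does not depend on the choice of $n$. This subcomplex increases with $\sigma$, and it contains both $\sigma$ and the chamber $g\dot w_0C$, where $w_0$ is the longest element. By the carrier lemma \cite[Lemma~10.1]{Bj}, the inclusion of the $(r-2)$-skeleton of $gXC$ is homotopic in $gX\Sigma$ to a constant map.
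\end{proof}

\begin{lemma}\label{lem:position}
Suppose that $G$ and its frame are defined over an infinite field $k$. Let $A$ be a local $k$-algebra with residue field $\kappa$, and let $\Omega\subseteq(G/P)_{\bar\kappa}$ be open and nonempty. Then the union $\cT^\Omega(A)$ of the chambers $aC$, $a\in G(A)$, with $\bar aP\in\Omega$ is nonempty and $(r-2)$-connected.
\end{lemma}
\begin{proof}
The set $G(k)$ is Zariski dense in $G_{\bar\kappa}$, so $\cT^\Omega(A)\neq\varnothing$. Let $a_1C,\dots,a_sC$ be chambers of $\cT^\Omega(A)$. Consider the following conditions on $g\in G(\bar\kappa)$, one for each pair $(j,w)$:
\[g^{-1}\bar a_j\in n_jP\text{ for some }n_j\in U^-(\bar\kappa),\quad\text{and}\quad gn_j\dot wP\in\Omega.\]
Each condition is open. By Lemma~\ref{lem:generic} it holds for some $g\in\bar a_jU(\bar\kappa)$. So some $g\in G(k)$ satisfies all of them. Since $A$ is local, $a_jC=gn_jC$ with $n_j\in U^-(A)$, and $gn_j\Sigma\subseteq\cT^\Omega(A)$. Now apply Lemma~\ref{lem:cone}.
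\end{proof}

\subsection{Unipotent radicals and homology}
The next lemma is a variant of a result of Yu.~Nesterenko and A.~Suslin \cite[\S1]{NS}.

\begin{lemma}\label{lem:affine}
Let $k$ be an infinite field and $k^\times\to L$ a central homomorphism of groups. Let $L$ act on a group $\cU$ which has a finite $L$-stable central series. Suppose that each quotient embeds $k^\times$-equivariantly into a $k$-vector space on which $c$ acts by a fixed positive power of $c$. Then $H_*(L)\cong H_*(\cU\rtimes L)$.
\end{lemma}
\begin{proof}
It suffices to consider coefficients in a prime field $\FF$. The quotients of the series are vector spaces over the prime field of $k$. If this field is not $\FF$, then $\cU$ is $\FF$-acyclic.

Otherwise, for $b>0$ the $k^\times$-module $H_b(\cU,\FF)$ has a finite filtration by subquotients of nonempty tensor products over $\FF$ of the given vector spaces. On such a tensor product $c$ acts by the diagonal of a multiadditive map in $D>0$ variables. Choose $c_0,\dots,c_D\in k$ such that all nonempty subsums $c_I$ are nonzero. The element $-\sum_{I\neq\varnothing}(-1)^{|I|}[c_I]$ of $\FF[k^\times]$ has augmentation $1$ and kills the tensor product. So some $\varepsilon\in\FF[k^\times]$ of augmentation $1$ kills $H_b(\cU,\FF)$. By centrality $\varepsilon$ acts as the identity on $H_*(L,H_b(\cU,\FF))$, so this group vanishes.
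\end{proof}

\section{Higher centrality and excision}

\subsection{Statement of the centrality theorem}\label{ss:setting}
Let $R$ be a domain and $h\in R$ a nonzero non-unit. Put $\Lambda=(1+hR)^{-1}R$. Let $G\leq\GL_n$ be a closed simple $R_h$-subgroup with a frame of rank $r\geq2$. Assume that $U(\Lambda_h)$ contains a generic element.

Fix a subgroup $\bK\leq G(R_h)\cap\GL_n(R)$ such that
\begin{equation}\label{eq:K}
g(1)\in\bK\quad\text{whenever }g\in G(R_h[T])\cap\GL_n(R[T])\text{ and }g(0)=1.
\end{equation}
For example, $\bK$ may be the whole intersection. Let $\Gamma_N$ be the kernel of $\bK\to\GL_n(R/h^N)$.

\begin{lemma}\label{lem:small}
Let $N\geq0$ and let $\nu$ be a cocharacter of $S$.
\begin{enumerate}
\item Every $v\in U_\nu(R_h)$ which is $h$-adically close enough to $1$ lies in $\Gamma_N$. In particular, for any $v\in U_\nu(R_h)$ one has ${}^{\nu(h^a)}v\in\Gamma_N$ for $a\gg0$.
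\item For $g\in\E(R_h)$ one has ${}^g\Gamma_{N'}\subseteq\Gamma_N$ for $N'\gg0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) apply \eqref{eq:K} to ${}^{\nu(T)}v$. For (2) we may assume that $g\in U_\nu(R_h)$. Then apply \eqref{eq:K} to $[{}^{\nu(T)}g,\gamma]$, where $\gamma\in\Gamma_{N'}$. In both cases the matrix in question and its inverse lie in $1+h^NM_n(R[T])$, by continuity.
\end{proof}

\begin{thm}[Higher centrality]\label{thm:central}
Let $M$ be an abelian group, $q<r$, $g\in\E(R_h)$ and $N\geq0$. For $N'\gg0$ the inclusion and the conjugation by $g$ induce the same map $H_q(\Gamma_{N'},M)\to H_q(\Gamma_N,M)$.
\end{thm}

\subsection{Complexes of commuting lifts}
Let $\Gamma$ be a normal subgroup of a group $\widetilde\Gamma$, and let $\phi\colon Z\to\widetilde\Gamma$ be a homomorphism from an abelian group. A \emph{lift} is a homomorphism $\psi\colon Z\to\widetilde\Gamma$ congruent to $\phi$ modulo $\Gamma$. Let $\mathcal S$ be the simplicial complex whose simplices are the finite sets of lifts with mutually commuting images. The group $\Gamma$ acts on $\mathcal S$ by conjugation.

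\begin{lemma}\label{lem:lifts}
For any $z_0,\dots,z_q\in Z$ the operator $\prod_{j=0}^q(\phi(z_j)-1)$ kills the image of the equivariant homology $H_q^\Gamma(\mathcal S,M)$ in $H_q(\Gamma,M)$.
\end{lemma}
\begin{proof}
The action on $\mathcal S$ extends to $\Gamma\rtimes_\phi Z$. So $Z$ acts on the spectral sequence
\[E^1_{ab}=\bigoplus_\sigma H_b(\Gamma_\sigma,M)\Longrightarrow H^\Gamma_{a+b}(\mathcal S,M)\]
of the ordered chain complex. Here $\sigma=(\psi_0,\dots,\psi_a)$ runs over the $\Gamma$-orbits of ordered simplices. An element $z\in Z$ has a preimage in $\Gamma\rtimes_\phi Z$ which acts as $\psi_0(z)$. This preimage fixes $\sigma$ and centralizes $\Gamma_\sigma$. Thus $Z$ acts trivially on $E^1$. Therefore $H_q^\Gamma(\mathcal S,M)$ has a filtration of length $q+1$ whose quotients are trivial $Z$-modules. It remains to note that the map to $H_q(\Gamma,M)$ is $Z$-equivariant.
\end{proof}

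We return to the setting of \S\ref{ss:setting}. Give $\Lambda_h$ the topology defined by the subgroups $h^N\Lambda$. Since $h$ lies in the Jacobson radical of $\Lambda$, the units of $\Lambda_h$ are open and inversion is continuous. Hence the big cell is open in $G(\Lambda_h)$, and its projection to $U^-(\Lambda_h)$ is continuous.

For $N\geq1$ consider the group $\Delta_N=G(\Lambda_h)\cap(1+h^NM_n(\Lambda))$, which contains $\Gamma_N$. Let $\cV_N$ be the simplicial complex with vertex set $\Delta_N$ whose simplices are the finite sets contained in a single coset $gP_J(\Lambda_h)$, $J\neq\Pi$.

\begin{lemma}\label{lem:proconn}
For every $N\geq1$ there is $N'\geq N$ such that each map from a sphere of dimension $\leq r-2$ to $\cV_{N'}$ is null-homotopic in $\cV_N$.
\end{lemma}
\begin{proof}
The complex $\cV_N$ is the nerve of the covering of $\Delta_NC\subseteq\cT(\Lambda_h)$ by the chambers $\gamma C$, $\gamma\in\Delta_N$. Their nonempty intersections are simplices. So $\cV_N\simeq\Delta_NC$ compatibly with inclusions, and we may work with the latter complexes.

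Let $v\in U(\Lambda_h)$ be generic. For $\delta$ in a neighbourhood $O$ of $1$ in $G(\Lambda_h)$ we can write
\[v^{-1}\delta\in n(\delta)P,\qquad v\,n(\delta)\dot w\in n_w(\delta)P\quad(w\in W(\Phi)),\]
where $n,n_w\colon O\to U^-(\Lambda_h)$ are continuous and $n(1)=1$. After shrinking $O$, the entries of all $n_w(\delta)$ lie in $h^{-l}\Lambda$ for one $l$. Put $b=\lambda(h^{-a})$, with $a$ so large that ${}^bn_w(O)\subseteq\Delta_N$ for all $w$. Then choose $N'\geq N$ with $b^{-1}\Delta_{N'}b\subseteq O$.

For $\gamma\in\Delta_{N'}$ and $\delta=b^{-1}\gamma b$ we get
\[\gamma C=bv\,n(\delta)C,\qquad bv\,n(\delta)\Sigma=\bigcup_w{}^bn_w(\delta)\,C\subseteq\Delta_NC.\]
Now Lemma~\ref{lem:cone} applies with $g=bv$.
\end{proof}

\begin{prop}\label{prop:unipotent}
Let $q<r$, and let $c_0,\dots,c_q\in R_h$ satisfy $e(c_jT)\in\GL_n(R[T])$. For every $N\geq1$ there is $N'$ such that $\prod_j(e(c_j)-1)$ kills the image of $H_q(\Gamma_{N'},M)$ in $H_q(\Gamma_N,M)$.
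\end{prop}
\begin{proof}
By Lemma~\ref{lem:proconn} choose $N'=N_0\geq N_1\geq\dots\geq N_q=N$ such that $a$-spheres in $\cV_{N_a}$ contract in $\cV_{N_{a+1}}$ for $a<q$.

A class $z\in H_q(\Gamma_{N'},M)$ is carried by a finite complex $Y\to B\Gamma_{N'}$ of dimension $\leq q$. Let $\widetilde Y$ be its $\Gamma_{N'}$-covering. The group $\Gamma_{N'}$ acts freely on $\widetilde Y$, and it acts on each $\cV_{N_a}$ by left translations. By induction on $a$ we map the $a$-skeleton of $\widetilde Y$ equivariantly to $\cV_{N_a}$. The resulting map $\widetilde Y\to\cV_N$ lands in an invariant subcomplex $\cV$ with finitely many orbits of vertices.

For a vertex $\gamma$ the matrices ${}^\gamma e(\pm c_jT)$ lie in $1+TM_n(\Lambda[T])$. Every element of $1+hR$ divides an element of $1+h^NR$. Clearing denominators for representatives of the orbits, we find $s\in1+h^NR$ such that
\[{}^\gamma e(sc_jT)\in\GL_n(R[T])\quad\text{for all $j$ and all vertices $\gamma$ of $\cV$.}\]
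By \eqref{eq:K} the elements $e(c_j)$ and ${}^\gamma e(sc_j)$ lie in $\bK$. They are congruent modulo $h^N\Lambda\cap R=h^NR$.

Define $\phi,\psi_\gamma\colon\ZZ^{q+1}\to\bK$ by sending the $j$-th basis vector to $e(c_j)$ and to ${}^\gamma e(sc_j)$, respectively. Then $\psi_\gamma$ is a lift of $\phi$ modulo $\Gamma_N$. By \eqref{eq:commute} the rule $\gamma\mapsto\psi_\gamma$ is an equivariant simplicial map $\cV\to\mathcal S$. So the image of $z$ comes from $H_q^{\Gamma_N}(\mathcal S,M)$, and Lemma~\ref{lem:lifts} applies.
\end{proof}

The passage from unipotence to triviality is a form of the Mautner phenomenon.

\begin{proof}[Proof of Theorem~\ref{thm:central}]
Put $\bG=\E(R_h)$ and $Q=H_q(\Gamma_N,M)$. By Lemma~\ref{lem:small}(2) the group $\bG$ acts on
\[V=\varinjlim_l\Hom(H_q(\Gamma_l,M),Q).\]
Each vector is fixed by some $\bG\cap\Gamma_l$. The theorem says that $g$ fixes the class of $\mathrm{id}_Q$, so it suffices to show that $V=V^{\bG}$.

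By Proposition~\ref{prop:unipotent} the operator $\prod_{j=0}^q(e(c_j)-1)$ vanishes on $V$ when the $c_j$ are divisible by a large power of $h$. Conjugating by powers of $\mu(h)$, we see that it vanishes for all $c_j\in R_h$. So if $V\neq V^{\bG}$, there is $v\notin V^{\bG}$ whose class in $V/V^{\bG}$ is fixed by $e(R_h)$.

Let $H$ be the stabilizer of this class. By \eqref{eq:weyl} and Lemma~\ref{lem:small}(1) we have $\mu(h^{-a})w_\theta\in H$ for all large $a$. Hence $\mu(h)\in H$. By the same lemma $H$ contains $U_\mu(R_h)$ and $U_{-\mu}(R_h)$, so $H=\bG$.

Thus $g'\mapsto g'v-v$ is a homomorphism from $\bG$ to the abelian group $V^{\bG}$. It vanishes on some $\bG\cap\Gamma_l$. Every element of $U_{\pm\mu}(R_h)$ is conjugate into this subgroup by a power of $\mu(h)$. So the homomorphism is zero, contrary to the choice of $v$.
\end{proof}

\subsection{Excision}
We use a functorial plus construction. For a fixed $h$ denote by $F(R)$ the homotopy fibre of $B\E(R)\to B\E(R_h)^+$. The base is simply connected, so $F(R)$ is connected.

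\begin{thm}\label{thm:excision}
Let $B$ be a regular domain containing an infinite field, and let $G$ be a simple $B$-group of isotropic rank $\geq2$. Let $A\supseteq B$ be a filtered union of regular domains containing $B$. Let $h\in B$ be a nonzero non-unit such that
\begin{enumerate}
\item $B/hB=A/hA$ and $\E(B_h)\cap\E(A)=\E(B)$;
\item over $B_h$ the group $G$ has a frame of rank $\geq r\geq2$ with a generic element.
\end{enumerate}
Then $H_q(F(B))\to H_q(F(A))$ is bijective for $q<r$.
\end{thm}
\begin{proof}
Embed $G$ into $\GL_n$ over $B$, see \cite[Corollary~3.2]{Th}. Let $R$ stand for $A$ or $B$, and put $\bG_R=\E(R_h)$. By Theorem~\ref{thm:K1} the group $\bK=\E(R)$ satisfies \eqref{eq:K}. Denote its congruence subgroups by $\Gamma_N^R$. By Lemma~\ref{lem:small}(2) they define a group topology on $\bG_R$.

We have $A_h=B_h+h^NA$ and $B_h\cap h^NA=h^NB$. By Lemma~\ref{lem:small}(1) the closure of $\bG_B$ in $\bG_A$ contains $U(A_h)$ and $U^-(A_h)$, so $\bG_B$ is dense. Together with (1) this gives
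\begin{equation}\label{eq:cosets}
\bG_B/\Gamma_N^B=\bG_A/\Gamma_N^A=:\Xi_N\qquad(N\geq0).
\end{equation}

Call a $\bG_A$-module \emph{smooth} if its vectors have open stabilizers. Let $\mathcal A_R$ be the homotopy fibre of $B\bG_R\to B\bG_R^+$. It is an acyclic space. For smooth $W$ put $L_q^R(W)=H_q(\mathcal A_R,W)$. Then $H_q(F(R))=L_q^R(\ZZ[\Xi_0])$. We prove by induction on $q<r$ that $L_q^B(W)\to L_q^A(W)$ is bijective for all smooth $W$.

Let $IW$ be the span of the vectors $gw-w$. By density it is the same for both groups, which settles the case $q=0$. Since the groups are perfect, $I(IW)=IW$. For $q>0$ the functors $L_q^R$ vanish on trivial modules. So we may assume that $q>0$ and $W=IW$.

Let $\Omega_R$ be the loop space of $B\bG_R^+$. The fibration $\mathcal A_R\to B\bG_R$ is pulled back from a simply connected base. It gives a natural spectral sequence
\[E^2_{ab}=H_a(\bG_R,H_b(\Omega_R,W))\Longrightarrow L^R_{a+b}(W).\]
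For the module $\ZZ[\Xi_N]$ its $E^2$-term is $H_a(\Gamma_N^R,H_b(\Omega_R))$, with trivial coefficients.

Take $g\in\bG_B$ and $w\in W$ fixed by $\Gamma_N^A$. For $N'\gg0$ consider the maps
\[\ZZ[\Xi_{N'}]\to\ZZ[\Xi_N]\to W,\qquad[1]\mapsto[g]-[1]\mapsto gw-w.\]
By Theorem~\ref{thm:central} we can choose $N'$ so that the first map is zero on $E^2_{ab}$ for $a+b=q$ and for both $R$. Sum over all pairs $(g,w)$ and apply $I$ to the source. We obtain a surjection $W_1\to W$ of smooth modules which is zero on these terms, and $W_1=IW_1$.

Repeating this $q+1$ times, we get a surjection $W'\to W$ which is zero on both $L_q^R$. If $W''$ is its kernel, then
\[L_q^R(W)=\ker\bigl(L_{q-1}^R(W'')\to L_{q-1}^R(W')\bigr).\]
The induction hypothesis finishes the proof.
\end{proof}

\section{Horrocks theorem along a generic direction}

In this section $G$ is a simple group over an infinite field $k$. We fix a frame whose torus $S$ is maximal split, and assume that its rank $r$ is at least $2$.

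\begin{thm}\label{thm:horrocks}
Let $i<r$, $d\geq1$ and $z\in H_i(\E(k[x_1,\dots,x_d]))$. There is a linear change of coordinates $k[x_1,\dots,x_d]=R[t]$, $R=k[x_1',\dots,x_{d-1}']$, with the following property. For every prime ideal $\mathfrak p$ of $R$ the image of $z$ in $H_i(\E(R_{\mathfrak p}[t]))$ comes from $H_i(\E(R_{\mathfrak p}))$.
\end{thm}

Let us outline the proof.
\begin{itemize}
\item \textbf{Step 1.} In \S\ref{ss:building} we attach to a local ring $A$ an analogue $\cB$ of the affine building at $t=\infty$. We do not need to know that it is connected.
\item \textbf{Step 2.} In \S\ref{ss:filtration} we compare $\cB$ with a subcomplex $\cB^0$ whose equivariant homology does not involve $t$. The method is modelled on P.~Abramenko's filtrations of twin buildings \cite{Ab}.
\item \textbf{Step 3.} In \S\ref{ss:direction} we lift $z$ to the equivariant homology of $\cB$. For this we specialize from the contractible building of the hyperplane at infinity.
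\end{itemize}

\subsection{Affine buildings over rings}\label{ss:building}
Let $\fa\subset X_*(S)\otimes\mathbb R$ be the $r$-simplex given by $\alpha(x)\geq0$ for $\alpha\in\Pi$ and $\theta(x)\leq1$. Since $G$ splits over an unramified extension of $k((u))$, Bruhat--Tits theory \cite{BT} attaches to each face $\tau$ of $\fa$ a parahoric group scheme $\cP_\tau$ over $k[[u]]$. It is a smooth affine model of $G$, compatible with extensions of $k$.

Let $D$ be a $k[[u]]$-algebra without $u$-torsion, so that $\cP_\tau(D)\leq G(D_u)$. Let $\cB(D)$ be the complex with one copy $g\tau$ of the simplex $\tau$ for each coset $g\cP_\tau(D)$, $g\in G(D_u)$. It is functorial in $D$. We use the following standard facts, in which $A$ is a $k$-algebra and $x$ is a rational interior point of $\tau$.

\begin{itemize}
\item[(B1)] The special fibre of $\cP_\tau$ has a connected reductive quotient $M_\tau$ of semisimple $k$-rank $r-\dim\tau$. The map $\cP_\tau(A[[u]])\to M_\tau(A)$ is onto. The groups $\cP_{\tau'}(A[[u]])$, $\tau'\supseteq\tau$, are the preimages of the standard parabolic subgroups. So the link of $\tau$ is the complex $\cT(A)$ of $M_\tau$. For the vertex $0$ one has $\cP_0=G$.
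\item[(B2)] One has $P_x(A)\leq\cP_\tau(A[[u]])$. In any representation of $G$, the matrix coefficients of an element of $\cP_\tau(D)$ from the $S$-weight $\chi$ to the weight $\chi'$ lie in $u^jD$, where $j=\lceil(\chi-\chi')(x)\rceil$.
\item[(B3)] Let $K/k$ be purely transcendental. Then $\cB(K[[u]])$ is the Bruhat--Tits building of $G$ over $K((u))$. It is contractible, and $\E(K((u)))$ is transitive on its chambers.
\end{itemize}

Now let $A$ be a regular local $k$-algebra with residue field $\kappa$. Put $t=u^{-1}$ and
\[\cB=\cB(A[[u]]),\qquad\cB^0=G(A[t])\cdot\fa\subseteq\cB.\]

\begin{lemma}\label{lem:B0}
The image of $H_*^{\E(A[t])}(\cB^0)$ in $H_*(\E(A[t]))$ comes from $H_*(\E(A))$.
\end{lemma}
\begin{proof}
The Gauss decomposition \cite[Exp.~XXVI, 5.2]{SGA} gives $G(A)=\E(A)P(A)$. By Theorem~\ref{thm:K1} we get $\cB^0=\E(A[t])\cdot\fa$. We compare this action with that of $\E(A)$ on $\E(A)\cdot\fa$. Both have quotient $\fa$.

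By (B2), an element of $G(A[t])$ fixing $\tau$ lies in $P_x(A[t])$ and has constant Levi component. So the two stabilizers of $\tau$ are $\cU\rtimes L$ and $U_x(A)\rtimes L$, where $\cU\leq U_x(A[t])$ and $L=L_x(A)\cap\E(A)$. A positive multiple of $x$ defines a central homomorphism $k^\times\to L$. By Lemma~\ref{lem:affine} both stabilizers have the homology of $L$. Hence $H_*^{\E(A)}(\E(A)\cdot\fa)\to H_*^{\E(A[t])}(\cB^0)$ is bijective.
\end{proof}

\subsection{A filtration of the building}\label{ss:filtration}

\begin{prop}\label{prop:pair}
The pair $(\cB,\cB^0)$ is $(r-1)$-connected.
\end{prop}
\begin{proof}
Put $\mathfrak g=\mathrm{Lie}(G_{\bar\kappa})$, and let $\mathfrak p_\tau\subset\mathfrak g((u))$ be the Lie algebra of $\cP_\tau$ over $\bar\kappa[[u]]$. For a simplex $g\tau$ of $\cB$ or of $\cB(\bar\kappa[[u]])$ define
\[f(g\tau)=\dim_{\bar\kappa}\ \mathfrak g((u))\big/\bigl(\mathrm{Ad}(\bar g)\mathfrak p_\tau+\mathfrak g[t]\bigr).\]
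This function is $G(A[t])$-invariant and does not increase on passing to faces. We claim that every simplex $\sigma=g\tau$ of $\cB$ has the following properties.
\begin{itemize}
\item[(i)] If $f(\sigma)>0$, there is a least face $\rho$ of $\sigma$ with $f(\rho)=f(\sigma)$.
\item[(ii)] The chambers $c\supseteq\sigma$ with $f(c)=f(\sigma)$ are those whose reduction lies in a certain nonempty open subset $\Omega$ of the flag variety $(M_\tau/Q)_{\bar\kappa}$. Here $Q$ is the standard minimal parabolic $k$-subgroup of $M_\tau$.
\end{itemize}

Choose a maximal torus $T\supseteq S_{\bar\kappa}$ and an order on its roots compatible with $\Pi$. Let $\mathfrak c\supseteq\fa$ be the corresponding closed alcove of $G_{\bar\kappa}$. Each simple affine root of $\mathfrak c$ restricts on $\fa$ to $0$, to an element of $\Pi$, or to $1-\theta$. So it is nonzero at no more than one vertex of $\fa$.

By the Birkhoff decomposition (see \cite{So}) we may replace $\bar g$ by an element $n$ of the normalizer of $T$ in $G(\bar\kappa((u)))$. Let $a_0,\dots,a_l$ be the simple affine roots of $n\mathfrak c$. Multiplying $n$ on the right by an element of the finite reflection group fixing $\tau$, we arrange that $a_j(0)\geq0$ whenever $a_j$ vanishes on $n\tau$.

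The parahoric algebra of a point $x$ is topologically spanned by $\mathrm{Lie}(T)[[u]]$ and the spaces $\mathfrak g_\alpha u^j$ with $\alpha(x)+j\geq0$. Therefore, for a face $\rho$ of $n\fa$, the number $f(\rho)$ counts the affine roots $b$ such that
\[b\geq0\text{ on }n\mathfrak c,\qquad b(0)<0,\qquad b|_\rho\neq0.\]
A root satisfying the first two conditions is a nonnegative combination of the $a_j$, and it involves some $a_j$ with $a_j(0)<0$. Thus $f(\rho)=f(n\fa)$ if and only if no $a_j$ with $a_j(0)<0$ vanishes on $\rho$. In particular, $f(n\tau)=f(n\fa)$. Each of these $a_j$ is nonzero at exactly one vertex of $n\tau$, which proves (i).

The function $f$ is upper semicontinuous on $(M_\tau/Q)_{\bar\kappa}$, because it is the codimension of the sum of a fixed subspace and an algebraically varying one. We have just seen that its minimum is $f(\sigma)$. This proves (ii). Since $M_\tau(k)$ is dense, every simplex of $\cB$ lies in a chamber with the same value of $f$.

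Next we show that $\cB^0=\{f=0\}$. Clearly $f(\fa)=0$. Conversely, let $g\fa$ be a chamber with $f=0$. By Birkhoff, its vertex $\bar g\cdot0$ is $G(\bar\kappa[t])$-equivalent to a point $\nu$ of the coroot lattice. The vanishing of $f$ means that $|\alpha(\nu)|\leq1$ for all roots, so $\nu=0$. The big cell of the loop group is open \cite[Lemma~2.3.5]{Zh} and $A$ is local. Hence $g\in G(A[t])\,G(A[[u]])$. By (B1) we have $G(A[[u]])\cdot\fa=G(A)\cdot\fa$, so $g\fa\subseteq\cB^0$.

Finally, let $s>0$. By (i) the complex $\{f\leq s\}$ is obtained from $\{f<s\}$ by attaching joins $\rho*L_\rho$ along $\partial\rho*L_\rho$. Here $\rho$ runs over the minimal simplices with $f=s$, and $L_\rho$ is the part of the link given by the simplices $\sigma\supsetneq\rho$ with $f(\sigma)=s$. By (ii), applied to $\rho$ and to these $\sigma$, we have $L_\rho=\cT^\Omega(A)$. By Lemma~\ref{lem:position} this complex is $(r-\dim\rho-2)$-connected; it is empty if $\dim\rho=r$. So $\partial\rho*L_\rho$ is $(r-2)$-connected, while $\rho*L_\rho$ is contractible. Each step of the filtration is therefore $(r-1)$-connected.
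\end{proof}

\subsection{Choice of the direction}\label{ss:direction}

\begin{proof}[Proof of Theorem~\ref{thm:horrocks}]
Put $\pi=\E(k[x_1,\dots,x_d])$. The class $z$ is carried by a finite complex $Y\to B\pi$ of dimension $\leq i$. Let $\widetilde Y$ be its $\pi$-covering.

Put $u=1/x_d$ and $y_j=x_j/x_d$ for $j<d$. Let $D=k[[u]][y_1,\dots,y_{d-1}]$ and $K=k(y_1,\dots,y_{d-1})$. Then $\pi\leq G(D_u)$. For $\varphi\in D\setminus uD$ we have $D_{\varphi u}\cap K[[u]]=D_\varphi$. So $\cB(D_\varphi)$ is a $\pi$-invariant subcomplex of $\cB(K[[u]])$.

These subcomplexes exhaust the building. Indeed, by (B3) any chamber equals $g\fa$, where $g$ is a product of points of $U$ and $U^-$. Chamber stabilizers are open, so these points may be replaced by close points over the dense subfield $\mathrm{Frac}(D)$ of $K((u))$.

Since the building is contractible, it receives an equivariant map from $\widetilde Y$. Since $Y$ is finite, this map lands in some $\cB(D_\varphi)$. Choose $p\in k^{d-1}$ at which the reduction of $\varphi$ modulo $u$ does not vanish. Put $x_j'=x_j-p_jx_d$ and $t=x_d$. The substitution $y_j\mapsto p_j+ux_j'$ sends $\varphi$ to a unit. So it defines a $k[[u]]$-algebra map $D_\varphi\to R[[u]]$. After inverting $u$, this map is the identity on $k[x_1,\dots,x_d]=R[t]$.

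Thus for $A=R_{\mathfrak p}$ we obtain a $\pi$-equivariant map $\widetilde Y\to\cB(A[[u]])$. The action on $\widetilde Y$ is free and $\dim Y\leq r-1$. By Proposition~\ref{prop:pair} the map can be deformed equivariantly into $\cB^0$. Now apply Lemma~\ref{lem:B0}.
\end{proof}

\section{Proof of main results}

For $R\subseteq R'$ write $H_j(R',R)=H_j(\E(R'),\E(R))$. Put $\NH_j(R)=H_j(R[t],R)$. This is the kernel of evaluation at $t=0$ on $H_j(\E(R[t]))$. These functors commute with filtered colimits.

\begin{lemma}\label{lem:serre}
Let $h\in R\subseteq R'$.
\begin{enumerate}
\item Suppose that $H_j(R'_h,R_h)=0$ for $j<i$ and $H_j(F(R'),F(R))=0$ for $j\leq i$. Then $H_i(R',R)\cong H_i(R'_h,R_h)$.
\item Suppose that $H_j(R'_h,R_h)=0$ for $j\leq i$ and $H_j(R',R)=0$ for $j<i$. Then there is a natural exact sequence
\[H_{i+1}(R'_h,R_h)\to H_i(F(R'),F(R))\to H_i(R',R)\to0.\]
\end{enumerate}
\end{lemma}
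\begin{proof}
Let $X$ be the homotopy pullback of $B\E(R')$ along $B\E(R_h)^+\to B\E(R'_h)^+$. There are Serre spectral sequences with untwisted coefficients
\begin{align*}
H_a\bigl(\E(R'_h),\E(R_h);H_b(F(R'))\bigr)&\Longrightarrow H_{a+b}(B\E(R'),X),\\
H_a\bigl(\E(R_h);H_b(F(R'),F(R))\bigr)&\Longrightarrow H_{a+b}(X,B\E(R)).
\end{align*}
We combine them with the exact sequence of the triple $(B\E(R'),X,B\E(R))$.

In case (1) the second abutment vanishes in degrees $\leq i$, and the first equals $H_i(R'_h,R_h)$ in degree $i$.

In case (2) the first abutment vanishes in degrees $\leq i$ and equals $H_{i+1}(R'_h,R_h)$ in degree $i+1$. So the second vanishes in degrees $<i$. Hence $H_b(F(R'),F(R))=0$ for $b<i$, and the second abutment equals $H_i(F(R'),F(R))$ in degree $i$.
\end{proof}

In the next two lemmas $k$ is an infinite field, $R_0$ is a smooth $k$-domain, and $G$ is a simple $R_0$-group of isotropic rank $\geq r\geq2$. Call an $R_0$-algebra \emph{admissible} if it is a domain and a localization of a smooth $k$-algebra. We fix $i<r$ and assume that
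\begin{equation}\label{eq:ind}
\NH_j(R)=0\quad\text{for all $j<i$ and all admissible $R$.}
\end{equation}

\begin{lemma}[Local-global principle]\label{lem:patch}
Let $R$ be admissible.
\begin{enumerate}
\item Suppose that over $R_h$ the group $G$ has a frame of rank $\geq r$ with a generic element. Then $\NH_i(R_h)$ is the colimit of $\NH_i(R)$ along $t\mapsto ht$.
\item An element of $\NH_i(R)$ is zero if it vanishes over all local rings of $R$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume that $h$ is not a unit. The ring $A=R+tR_h[t]$ is the colimit of $R[t]$ along $t\mapsto ht$. We have $A/hA=R/hR$ and $A_h=R_h[t]$. Evaluation at $t=0$ shows that $\E(R_h)\cap\E(A)=\E(R)$. Theorem~\ref{thm:excision} and Lemma~\ref{lem:serre}(1) give $H_i(A,R)=\NH_i(R_h)$.

(2) This is Quillen's argument. Given such an element $z$, let $\mathfrak q$ be the set of $a\in R$ with $z(t+as)=z(t)$ in $H_i(\E(R[t,s]))$. It is an ideal. Outside any maximal ideal there is an $h$ as in (1) such that $z$ vanishes over $R_h$. Apply (1) to the ring $R[t]$, the variable $s$ and the element $z(t+s)-z(t)$. We see that $\mathfrak q$ contains a power of $h$. So $1\in\mathfrak q$, and $z(s)=z(0)=0$.
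\end{proof}

\begin{lemma}\label{lem:nis}
Let $B\subseteq A$ be admissible local rings. Let $h\in B$ be a nonzero non-unit such that $B/hB=A/hA$ and $\NH_i(B_h)=\NH_i(A_h)=0$.
\begin{enumerate}
\item If $\NH_i(B)=0$, then $\NH_i(A)=0$.
\item If $\NH_i(A)=\NH_{i+1}(A_h)=0$, then $\NH_i(B)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:K1} we have $G(B)\cap\E(B_h)=\E(B)$, and the same holds for $B[t]$. Frames and generic elements exist over $B$. So Theorem~\ref{thm:excision} applies to $B\subseteq A$ and to $B[t]\subseteq A[t]$. Hence the group $\mathcal N=H_i(F(R[t]),F(R))$ is the same for $R=B$ and $R=A$. Lemma~\ref{lem:serre}(2) gives compatible exact sequences
\[\NH_{i+1}(R_h)\to\mathcal N\to\NH_i(R)\to0,\qquad R=B,A.\]
In case (1) the first arrow is onto for $B$, hence also for $A$. In case (2) we get $\mathcal N=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
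It suffices to show that $\NH_i(R)=0$ in the stated range. Indeed, $\K_1^G(R[t])=\K_1^G(R)$ by Theorem~\ref{thm:K1}. So the assertion on $H_i(G)$ follows from the Hochschild--Serre spectral sequence. The assertion on $\K_i^G$ follows from the relative Hurewicz theorem, since $B\E(R)^+$ is a retract of $B\E(R[t])^+$ and both spaces are simply connected.

\emph{Reduction to smooth algebras.} Let $k_0$ be the prime field of $k$. By Popescu's theorem \cite{Sw}, $R$ is a filtered colimit of smooth $k_0$-algebras. So $R'=R\otimes_{k_0}k$ is a filtered colimit of smooth $k$-algebras, where $k$ acts through the second factor. Multiplication gives a retraction $R'\to R$. Thus $\NH_i(R)$ is a retract of $\NH_i(R')$.

In case (a) let $G$ be extended from $G_0$. We then replace $R'$ by the coordinate ring of the smooth affine $R'$-scheme $\mathrm{Isom}(G\times_RR',G_0\times_kR')$. This ring still retracts onto $R$, by means of the identity isomorphism. Over it $G$ is extended from the second copy of $k$.

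Now pass to a finite stage of the colimit and use the K\"unneth formula to separate its components. We are reduced to proving that $\NH_i$ vanishes on admissible rings, where $R_0=k$ in case (a). We argue by induction on $i$, so \eqref{eq:ind} holds.

By Lemma~\ref{lem:patch}(2) it suffices to treat admissible local rings. For these we use induction on the dimension $\delta$. For a field we apply Theorem~\ref{thm:horrocks} over that field, with $d=1$. Let $\delta>0$. By Lemma~\ref{lem:patch}(2), $\NH_i$ vanishes on all admissible rings of dimension $<\delta$.

\emph{Case (a).} Let $z\in H_i(\E(k[x_1,\dots,x_d]))$, and choose coordinates as in Theorem~\ref{thm:horrocks}. Then $z-z|_{t=0}$ vanishes locally, so it is zero by Lemma~\ref{lem:patch}(2). Induction on $d$ gives $H_i(\E(k[x_1,\dots,x_d]))=H_i(\E(k))$. So $\NH_i$ vanishes on polynomial rings over $k$. By Lemma~\ref{lem:patch}(1) it also vanishes on their localizations.

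Let $A$ be an admissible local ring of dimension $\delta$. Apply Gabber's presentation lemma \cite[Theorem~3.1.1]{CHK} to a prime divisor through its closed point. It provides a local ring $B$ of an affine space over $k$, an essentially \'etale local map $B\to A$, and a nonzero non-unit $h\in B$ with $B/hB=A/hA$. The rings $A_h$ and $B_h$ have dimension $<\delta$. Lemma~\ref{lem:nis}(1) gives $\NH_i(A)=0$.

\emph{Case (b).} Let $B$ be an admissible local ring of dimension $\delta$ with residue field $\kappa$. Let $k_1$ be the algebraic closure of $k_0$ in $k$; it is a perfect field. The group $G_\kappa$ descends to a group $G_1$ of isotropic rank $\geq r$ over an infinite subfield $\kappa_1\subseteq\kappa$ which is finitely generated over $k_1$.

Since $\kappa_1/k_1$ is separably generated, $\kappa_1$ lifts to the henselization of $B$. There $G$ and $G_1$ become isomorphic, because their scheme of isomorphisms is smooth. Both things already happen over some standard \'etale neighbourhood
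\[A=\bigl(B[y]/(\varphi)\bigr)_{(\mathfrak m_B,y)},\qquad\varphi(0)\in\mathfrak m_B,\quad\varphi'(0)\in B^\times.\]
Since $i+1\leq r-1$, case (a) shows that $\NH_i$ and $\NH_{i+1}$ vanish on all localizations of $A$. Put $h=\varphi(0)$, so that $A/hA=B/hB$. If $h=0$, then $B=A$. Otherwise Lemma~\ref{lem:nis}(2) gives $\NH_i(B)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:motivic}]
The identification of $\mathrm{KV}_i^G(R)$ with the set of $\mathbb A^1$-homotopy classes is \cite[Theorem~4.3.1]{AHW}. By Theorem~\ref{thm:K1}, $\E(R[\Delta^\bullet])$ is the identity component of $G(R[\Delta^\bullet])$. Its classifying space is simply connected, so we have a map $B\E(R)^+\to B\E(R[\Delta^\bullet])$.

The relative homology of this map is the abutment of a spectral sequence with $E^1_{ab}=H_b(R[\Delta^a],R)$. These groups vanish for $a=0$, and by Theorem~\ref{thm:main} they vanish for $b<r$. So the map is $r$-connected.
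\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arith}]
Let $h\in\mathcal O$ be a nonzero non-unit such that $G$, its embedding and a frame of rank $\geq r$ extend over $\mathcal O_h$. Take $R=\mathcal O$ and $\bK=G(F)\cap\GL_n(\mathcal O)$ in \S\ref{ss:setting}. Then $\Lambda_h=F$ is an infinite field, so a generic element exists by Lemma~\ref{lem:generic}. Apply Theorem~\ref{thm:central} with $M=\FF$ and dualize. We find that $\E(\mathcal O_h)$ acts trivially on $\varinjlim_NH^q(\Gamma(h^N),\FF)$.

For a Chevalley group every nonzero non-unit $h$ is allowed, and for a unit $h$ the action is inner. This proves the second assertion. In general all sufficiently divisible $h$ are allowed, and $\E(F)=\bigcup_h\E(\mathcal O_h)$. The first assertion follows by passing to the colimit.
\end{proof}

\end{document}
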